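\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\R}{\mathbb R}
\newcommand{\bA}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1: #2.}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\title[Hyperbolic groups in Hilbert geometry]{Every hyperbolic group is convex cocompact in a Gromov hyperbolic Hilbert geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction and statements}

This paper proves that the hyperbolic groups are exactly the groups which act convex cocompactly on a Hilbert geometry with ideal triangles of bounded area, once the geometry is allowed to live in a Hilbert space.

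A \emph{convex domain} is a non-empty bounded open convex subset $\cC$ of a real Banach space. If $u\ne v$ are in $\cC$, and their line meets $\partial\cC$ at $a$ and $b$ in the order $a,u,v,b$, their Hilbert distance is
\[
d_\cC(u,v)=\frac12\ln\frac{\|v-a\|\,\|u-b\|}{\|u-a\|\,\|v-b\|}.
\]
We regard $\cC$ as lying in an affine hyperplane $\bA=\{\theta=1\}$ of a Banach space $V$, with $\theta\in V^*$, and write $\widehat\cC=\R_{>0}\,\cC$. Birkhoff's formula (see \cite{LN}) reads
\begin{equation}\label{birk}
d_\cC(u,v)=\tfrac12\ln\bigl(M(u/v)M(v/u)\bigr),
\end{equation}
where $M(u/v)=\inf\{t>0: tv-u\in\widehat\cC\}$. The right side is unchanged when $u$ and $v$ are multiplied by positive numbers. Hence the bounded invertible operators of $V$ which preserve $\widehat\cC$ act on $\cC$ by isometries, called \emph{projective transformations}.

An \emph{ideal triangle} is the convex hull of three non-collinear points of $\partial\cC$ which meets $\partial\cC$ only at these points. Its \emph{area} is its two-dimensional Hausdorff measure for $d_\cC$. Colbois, Vernicos and Verovic \cite{CVV} proved that the ideal triangles of a $\delta$-hyperbolic Hilbert geometry have area bounded in terms of $\delta$ alone, and conversely that a bound on these areas gives a bound on $\delta$. Gromov hyperbolic plane domains are strictly convex with $C^1$ boundary \cite{KN,Ben03}, and the geodesics of a strictly convex domain are its segments \cite{dlH}. These results concern plane sections only. So, in any Banach space, \emph{a convex domain is Gromov hyperbolic if and only if its ideal triangles have bounded area}, and it is then strictly convex.

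An action of a group $\Gamma$ on $\cC$ by projective transformations is \emph{convex cocompact} if
\begin{itemize}
\item the set $\{g\in\Gamma:d_\cC(u,gu)\le r\}$ is finite for all $u\in\cC$ and $r>0$;
\item some non-empty closed convex subset $Y$ of $\cC$ is of the form $\Gamma Y_0$ with $Y_0$ compact.
\end{itemize}

\medskip
In finite dimension, when $Y=\cC$, Benoist \cite{Ben04} showed that $\Gamma$ is hyperbolic if and only if $\cC$ is strictly convex. Danciger, Gu\'eritaud and Kassel \cite{DGK} and Zimmer \cite{Zim} related convex cocompact actions on strictly convex domains to Anosov representations. It is a central problem to know which hyperbolic groups occur (see \cite[\S3]{Can}). The cubulated ones have Anosov representations, by Douba, Fl\'echelles, Weisman and Zhu \cite{DFWZ}, but some hyperbolic groups are not even linear \cite{Kap}.

In infinite dimension, attention has gone to the unit ball of $\ell^2$, which is the real hyperbolic space \cite{BIM,MP,Xu,DS}. Its distance is of negative type \cite{FH}, so groups with property (T) act on it with bounded orbits. The theorem of Bonk and Schramm \cite{BS} does place every hyperbolic group in a real hyperbolic space, but not equivariantly. Finally, a recent preprint \cite{OAI} gives a hyperbolic group with no geometric action on a proper CAT(0) space. Thus none of these models of negative curvature carries all hyperbolic groups with their actions. Hilbert geometry does.

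\begin{theo}\label{main}
For a finitely generated group $\Gamma$ the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is Gromov hyperbolic.
\item $\Gamma$ acts faithfully and convex cocompactly on a convex domain of the Hilbert space $\ell^2$ whose ideal triangles have bounded area.
\item $\Gamma$ acts convex cocompactly on a strictly convex domain of some Banach space.
\end{enumerate}
\end{theo}

The large scale geometry of the action can be prescribed.

\begin{theo}\label{metric}
Let an infinite group $\Gamma$ act properly and cocompactly by isometries on a proper geodesic Gromov hyperbolic space $X$, and let $o\in X$.
\begin{enumerate}[\rm(a)]
\item For every $\eps>0$, the action in Theorem \ref{main}\,(2) can be chosen so that, for some $u\in\cC$ and $s,C>0$, and all $g\in\Gamma$,
\[
d_X(o,go)-C\le s\,d_\cC(u,gu)\le(1+\eps)\,d_X(o,go)+C .
\]
\item If $X$ is ${\rm CAT}(\kappa)$ with $\kappa<0$, then $\Gamma$ acts faithfully and convex cocompactly on a Gromov hyperbolic convex domain $\cC$ of a closed subspace of $\ell^p$, for some even integer $p$, in such a way that for $u\in\cC$
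\[
\sup_{g\in\Gamma}\,|d_\cC(u,gu)-d_X(o,go)|<\infty .
\]
\end{enumerate}
\end{theo}

In particular, the marked length spectrum of every closed negatively curved Riemannian manifold is that of a convex cocompact Hilbert geometry. Another consequence of the construction is that every hyperbolic group satisfies, on Hilbert space, the singular value condition which characterizes projective Anosov representations in finite dimension (see \cite{BPS}). For an operator $T$, let $s_1(T)=\|T\|$ and let $s_2(T)$ be the distance from $T$ to the operators of rank at most one.

\begin{cor}\label{anosov}
Every hyperbolic group $\Gamma$ has a faithful representation $\pi\colon\Gamma\to\GL(\ell^2)$ such that $s_2(\pi(g))\le Ce^{-c|g|}s_1(\pi(g))$ for some $C,c>0$ and all $g\in\Gamma$.
\end{cor}

The implication (2)$\Rightarrow$(3) of Theorem \ref{main} was recalled above, and (3)$\Rightarrow$(1) is a short adaptation of an argument of Benoist (Section \ref{sec1}). The main work is (1)$\Rightarrow$(2). In Section \ref{sec2} we build a representation of $\Gamma$ by counting weighted quasi-geodesics. In Section \ref{sec3} we turn this representation into a convex domain and prove that the domain is hyperbolic. Four technical lemmas are left to an Appendix.

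We write $f\lesssim g$ if $f\le Cg$ for a constant $C$ which depends only on the data fixed beforehand, and $f\asymp g$ if $f\lesssim g\lesssim f$. A subscript indicates a further dependence. For standard facts on hyperbolic spaces we refer to \cite{BH}.

\section{Strict convexity implies hyperbolicity of the group}\label{sec1}

In this section we prove

\begin{prop}\label{easy}
A group which acts convex cocompactly on a strictly convex domain $\cC$ is hyperbolic.
\end{prop}

The following observation goes back to Benoist \cite{Ben03,Ben04}. It will be used again in Section \ref{sec3}.

\begin{lema}\label{limit}
Let convex domains $D_n$ converge, for the Hausdorff distance, to a strictly convex domain $D$. Suppose that $a_n,b_n,c_n\in D_n$ converge, and that $u_n\in[a_n,b_n]$ converges to a point of $D$. Then the distances $d_{D_n}(u_n,[a_n,c_n]\cup[b_n,c_n])$ are bounded.
\end{lema}

\begin{proof}
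Let $a,b,c$ be the limits. Each point of $D$ has a neighbourhood which lies in $D_n$ for large $n$, so it is enough to find a point of $D$ on $[a,c]\cup[b,c]$. We may assume $a,b\in\partial D$. Then $a\ne b$, because $[a,b]$ meets $D$. So $c$ differs from one of them, say $a$, and $(a+c)/2\in D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{easy}]
A closed ball of $(Y,d_\cC)$ is covered by finitely many translates of $Y_0$, so it is compact. For $u\in Y$, the set $\frac12(u+Y)\subset Y$ is bounded for $d_\cC$. Hence $Y$ is relatively compact for the norm. If the triangles of $Y$ were not uniformly slim, we could find $a_n,b_n,c_n\in Y$ and $u_n\in[a_n,b_n]\cap Y_0$ with $d_\cC(u_n,[a_n,c_n]\cup[b_n,c_n])\to\infty$. A subsequence would contradict Lemma \ref{limit} with $D_n=\cC$. Thus $Y$ is a proper geodesic hyperbolic space, and the \v Svarc--Milnor lemma applies.
\end{proof}

\section{From hyperbolic groups to dominated representations}\label{sec2}

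From now on $\Gamma$ is an infinite hyperbolic group with a word metric $d$, and $|x|=d(1,x)$. We denote by $[x,y]$ a geodesic of the Cayley graph and by $(x|y)_w$ the Gromov product. We fix an integer $\delta\ge1$ such that geodesic triangles are $\delta$-slim and
\begin{gather}
(x|y)_w\ge\min\{(x|z)_w,(z|y)_w\}-\delta,\label{four}\\
(x|y)_w\le d(w,[x,y])\le(x|y)_w+\delta.\notag
\end{gather}

Let $V$ be a Banach space isometric to a closed subspace of $\ell^p$, where $p\geq 2$ is an even integer. Given a representation $\pi\colon\Gamma\to\GL(V)$, a vector $e_1\in V$ and a form $\theta\in V^*$, we put
\[
e_x=\pi(x)e_1,\qquad \theta_x=\theta\circ\pi(x)^{-1},\qquad \|v\|_x=\|\pi(x)^{-1}v\|.
\]
The \emph{kernel} $K(x,y)=\theta_x(e_y)$ is invariant under left translations.

\begin{defi}
The triple $(\pi,e_1,\theta)$ is a \emph{positively dominated representation} if there are $\sigma>0$ and a positive sequence $\eps(n)$ decreasing to $0$ such that, for all $x,y\in\Gamma$ and $v\in V$:
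\begin{enumerate}[(D1)]
\item $K(x,y)\gtrsim e^{\sigma d(x,y)}$, and $K(x,y)\asymp K(x,z)K(z,y)$ for every vertex $z$ of a geodesic $[x,y]$;
\item $\|v\|_x\lesssim K(x,y)\|v\|_y$;
\item $\|v\|_x\le\eps(d(x,y))\,K(x,y)\|v\|_y$ whenever $\theta_x(v)=0$.
\end{enumerate}
We call it \emph{faithful} if $\pi(g)$ is scalar only for $g=1$.
\end{defi}

This section is devoted to the following two existence results.

\begin{theo}\label{rephilb}
For every $\eps>0$, the group $\Gamma$ has a faithful positively dominated representation on $\ell^2$ such that, for some $\sigma,C>0$,
\[
\sigma d(x,y)-C\le\ln K(x,y)\le(1+\eps)\sigma d(x,y)+C.
\]
\end{theo}

\begin{theo}\label{replp}
Under the assumptions of Theorem \ref{metric}\,(b), the group $\Gamma$ has a faithful positively dominated representation on a closed subspace of some $\ell^p$, $p$ even, such that $\ln K(x,y)=d_X(xo,yo)$.
\end{theo}

\subsection{Counting chains}

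Put $A=20\delta$. Fix an integer $L\ge100A$ and a number $\lambda\ge2$. Let $N$ be the cardinality of a ball of radius $2L$, and put
\[
L'=L-3A,\qquad \tau=(2N\lambda)^{-320}.
\]
A \emph{step} is a pair $(a,b)\in\Gamma^2$ with $L\le d(a,b)\le2L$. It \emph{moves away from} $x$ if $d(x,b)\ge d(x,a)$. When a step appears as an argument of $d$ or $K$, it stands for its origin $a$. A \emph{chain} is a sequence $(x_0,\dots,x_k)$, $k\ge1$, whose consecutive pairs are steps and such that
\[
(x_{i-1}|x_{i+1})_{x_i}\le A\qquad(0<i<k).
\]
An interior vertex $x_i$ is \emph{straight} if this product is $0$, and is a \emph{corner} otherwise. A chain with $i$ straight vertices and $j$ corners has \emph{weight} $\lambda^i\tau^j$. Chains are quasi-geodesics. The precise facts that we need are Lemmas \ref{chain} and \ref{glue} of the Appendix.

Let $S$ be the set of steps. For $s=(a,b)$ and $t=(b,c)$ such that $(a,b,c)$ is a chain, let $P(s,t)$ be the weight of this chain. Put $P(s,t)=0$ for all other pairs, and $W=\sum_{n\ge0}P^n$. Then $W(s,t)$ is the total weight of the finitely many chains with first step $s$ and last step $t$.

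Let $K(x,y)$ be the total weight of the chains from the closed ball $B(x,L)$ to $B(y,L)$. This will be the kernel of our representation. We have
\begin{equation}\label{growth}
\max\{1,\lambda^{d(x,y)/L-2}\}\le K(x,y)\lesssim(N\lambda)^{d(x,y)/L'}.
\end{equation}
Indeed, if $d(x,y)\ge L$ we may cut $[x,y]$ into $\lfloor d(x,y)/L\rfloor$ steps, and otherwise any step of length $L$ issued from $y$ is counted. The upper bound holds because a chain counted in $K(x,y)$ has at most $(d(x,y)+2L)/L'$ steps.

\begin{lema}\label{mult}
If $(x|y)_z\le r$, then $K(x,z)K(z,y)\asymp_rK(x,y)$.
\end{lema}

\begin{proof}
We first prove $\lesssim_r$. Put $R=2r+10L$. Let $\omega$ and $\omega'$ be chains counted in $K(x,z)$ and $K(z,y)$. Let $u$ be the last straight vertex of $\omega$ at distance at least $R$ from both $x$ and $z$, and discard the part of $\omega$ from $u$ on. If there is no such vertex, discard all of $\omega$ and put $u=x$. Symmetrically, let $u'$ be the first straight vertex of $\omega'$ at distance at least $R$ from both $z$ and $y$, and discard the part of $\omega'$ up to $u'$. If there is none, discard all of $\omega'$ and put $u'=y$.

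A discarded part has an end in $B(z,L)$ and has $O_r(1)$ straight vertices. So the total weight of all possible discarded parts is $\lesssim_r\sum_j(N\tau)^j\le2$. In particular, the pairs for which both chains are entirely discarded contribute $\lesssim_r1\le K(x,y)$.

Consider another pair. Since $z$ is within $r+\delta$ of $[x,y]$, Lemma \ref{chain}\,(c) shows that $u$ and $u'$ are within $5\delta$ of $[x,y]$. If $u\neq x$, then the step of $\omega$ ending at $u$ moves away from $x$ by Lemma \ref{chain}\,(a). Moreover $d(x,u)+d(u,z)\le d(x,z)+5L$ by Lemma \ref{chain}\,(b), so $d(x,u)\le d(x,z)-2r-5L$. The symmetric statements hold if $u'\ne y$. Therefore
\[
d(x,u)+d(y,u')\le d(x,z)+d(y,z)-2r-5L\le d(x,y)-5L,
\]
and $d(x,u')\ge d(x,u)+5L$. By Lemma \ref{glue}, joining the two remaining parts by a subdivided geodesic from $u$ to $u'$ gives a chain counted in $K(x,y)$. Its weight is at least $\tau^2$ times the product of the weights of the remaining parts, an empty part having weight $1$. This chain and the two discarded parts determine $(\omega,\omega')$. Summing gives $K(x,z)K(z,y)\lesssim_rK(x,y)$.

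As $K\ge1$, it follows that $K$ changes by a bounded factor when its arguments move by a bounded distance. Finally, by Lemma \ref{chain}\,(c), every chain counted in $K(x,y)$ has a step $(a,b)$ at distance $O_r(1)$ from $z$. The chains through this step have total weight at most $K(x,b)K(a,y)\lesssim_rK(x,z)K(z,y)$.
\end{proof}

Thus $K$ satisfies (D1), and $W(s,t)\lesssim K(s,t)$. The next lemma says that, between two distant balls, $W$ has almost rank one.

\begin{lema}\label{minor}
Let $n=d(x,y)\ge1$. If the steps $s,s'$ are within $r$ of $x$ and the steps $t,t'$ are within $r$ of $y$, then
\[
|W(s,t)W(s',t')-W(s,t')W(s',t)|\lesssim_r K(x,y)^2/n .
\]
\end{lema}

\begin{proof}
Each product is the total weight of a family of pairs of chains, and is $\lesssim_rK(x,y)^2$. No chain visits a step twice. So, as in the lemma of Lindstr\"om, Gessel and Viennot \cite{Lin,GV}, the pairs with a common step cancel out when we exchange the tails after the first common step. It suffices to bound, in each family, the weight of the pairs $(\omega,\omega')$ with no common step. We may assume that $n$ is large in terms of $r$.

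Choose at least $n/(40L)$ disjoint intervals of length $20L$ inside $[2r+10L,\,n-2r-10L]$. Call such an interval $I$ \emph{clean} for $(\omega,\omega')$ if neither chain has a corner $v$ with $d(x,v)\in I$.

A pair with fewer than $n/(80L)$ clean intervals has at least $n/(80L)$ corners. Each chain has at most $2n/L+O_r(1)$ steps. So these pairs have total weight
\[
\lesssim_r(N\lambda)^{4n/L}\tau^{n/(80L)}=2^{-4n/L}\lesssim K(x,y)^2/n .
\]

Now let $I$ be clean for a pair with no common step. By Lemma \ref{chain}, the vertices $v$ of the two chains with $d(x,v)\in I$ are within $5\delta$ of $[x,y]$. The steps at these vertices move away from $x$, and their reverses move away from $y$. Among these vertices choose $z,z'$ on $\omega$ and a step $(a,b)$ of $\omega'$ such that
\[
d(x,z)+L\le d(x,a),\qquad d(x,b)+L\le d(x,z').
\]
Replace the part of $\omega$ between $z$ and $z'$ by a subdivided geodesic from $z$ to $a$, the step $(a,b)$, and a subdivided geodesic from $b$ to $z'$. By Lemma \ref{glue} we get a chain $\tilde\omega$. Only $O(1)$ steps have changed, so its weight is comparable to that of $\omega$.

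The chains $\tilde\omega$ and $\omega'$ have a common step, and every common step is one of the inserted steps. Thus $(\tilde\omega,\omega')$ determines the place of the modification up to a bounded distance, and comes from $O(1)$ triples $(\omega,\omega',I)$. Hence the weights of the pairs with no common step, each counted once for every clean interval, add up to $\lesssim_rK(x,y)^2$. Those with at least $n/(80L)$ clean intervals therefore have total weight $\lesssim_rK(x,y)^2/n$.
\end{proof}

\subsection{Proof of Theorem \ref{rephilb}}

We conjugate the translation action by an operator $I-P_x$. For free groups this device is due to Pytlik and Szwarc \cite{PS}, who used it with a parameter in the unit disc to obtain uniformly bounded representations. Here the parameter $\lambda$ is large.

\step{1}{The Hilbert space}
Let $\one_x^+$ be the diagonal projection onto the steps which move away from $x$. Put $\one_x^-=I-\one_x^+$ and $P_x=\one_x^+P$. The matrix $P$ is bounded on $\ell^2(S)$, since its entries are bounded and each row and column has $O(1)$ non-zero entries.

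Let $V_0$ be the space of finitely supported functions on $S$. By Lemma \ref{chain}\,(a), each $c\in V_0$ is killed by a power of $P_x$. Hence $I-P_x$ is invertible on $V_0$, and by the same lemma
\[
J_x:=(I-P_x)^{-1}=\one_x^-+\one_x^+W .
\]
Put $\|c\|_x=\|J_xc\|_{\ell^2(S)}$, and let $V$ be the completion of $V_0$ for the norm attached to $x=1$. It is isometric to $\ell^2$. Let $\pi$ be the action of $\Gamma$ on $V_0$ by translations, so that $\|c\|_x=\|\pi(x)^{-1}c\|$.

\step{2}{Change of base point}
We have $J_xc=TJ_yc$, where $T=J_x(I-P_y)$. Since $I-P_y=I-P+\one_y^-P$ and $W(I-P)=I$,
\begin{equation}\label{T}
T=\bigl(I-\one_x^-P_y+\one_x^+\one_y^-P\bigr)+UP,\qquad U=\one_x^+(W-I)\one_y^- .
\end{equation}
The bracket has norm $O(1)$.

Suppose $U(s,t)\ne0$. Then there is a chain with at least two steps which begins with $s$ and ends with $t$. By Lemma \ref{chain}\,(a), all its steps move away from $x$ and none moves away from $y$. If $(a,b)$ is one of them, other than the first, then $(x|b)_a\le A+\delta$ and $(y|b)_a>L/2$. So $(x|y)_a\le A+2\delta$ by \eqref{four}. Consequently $s$ and $t$ lie at distance $O(1)$ from $[x,y]$, with $d(x,s)\le d(x,t)$. Lemma \ref{mult} and \eqref{growth} give
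\[
U(s,t)\lesssim\frac{K(x,y)}{K(x,s)K(t,y)}\lesssim K(x,y)\,\lambda^{-(d(x,s)+d(t,y))/L}.
\]
Near $[x,y]$ there are $O(1)$ steps at each given distance from $x$, or from $y$. Hence the Hilbert--Schmidt norm of $U$ is $\lesssim K(x,y)$. This proves (D2). In particular $\pi$ extends to a representation by bounded operators on $V$. It is faithful because $\Gamma$ acts freely on $S$.

Let $U_r$ be the part of $U$ where $d(x,s)\le r$ and $d(t,y)\le r$. The same estimate gives $\|U-U_r\|\lesssim\lambda^{-r/L}K(x,y)$. If $n=d(x,y)>2r$, the non-zero $2\times2$ minors of $U_r$ are minors of $W$, and there are $O_r(1)$ of them. By Lemma \ref{minor},
\[
s_2(U_r)^2\le\|\Lambda^2U_r\|\lesssim_rK(x,y)^2/n .
\]
Choosing first $r$ and then $n$ large in \eqref{T}, we conclude that
\begin{equation}\label{rankone}
s_2(T)/K(x,y)\longrightarrow0\quad\text{as }d(x,y)\to\infty .
\end{equation}

\step{3}{The vector and the form}
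Let $e_y\in V_0$ be the indicator function of the steps ending in $B(y,L)$. Let $\theta_x(c)$ be the sum of $(Wc)(s)$ over the steps $s$ starting in $B(x,L)$. These families are equivariant, and $\theta_x(e_y)=K(x,y)$.

If $f=J_xc$, then $Wc=f+W\one_x^-Pf$. Along a chain whose last step does not move away from $x$, the distance to $x$ decreases. So $\theta_x(c)$ is a finite linear combination of coordinates of $f$, and $\theta_x$ is continuous.

It remains to check (D3), and by (D2) we may assume that $d(x,y)$ is large. By \eqref{rankone} there are a vector $w$ with $\|w\|_x=1$ and a form $\chi$ with $|\chi(v)|\lesssim\|v\|_y$ such that
\[
\|v-K(x,y)\chi(v)w\|_x\le\zeta K(x,y)\|v\|_y\qquad(v\in V),
\]
where $\zeta\to0$ as $d(x,y)\to\infty$. Applying $\theta_x$ with $v=e_y$ gives $|1-\chi(e_y)\theta_x(w)|\lesssim\zeta$, so $|\theta_x(w)|\gtrsim1$. Applying $\theta_x$ with $v\in\ker\theta_x$ then gives $|\chi(v)|\lesssim\zeta\|v\|_y$. Hence $\|v\|_x\lesssim\zeta K(x,y)\|v\|_y$, which is (D3).

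Finally, \eqref{growth} gives the required bounds on $\ln K$, with $\sigma=(\ln\lambda)/L$, if we choose first $L$ and then $\lambda$ large enough. \qed

\subsection{Proof of Theorem \ref{replp}}

Here we use a weighted space of functions with $p$-summable gradient, in the spirit of Bourdon and Pajot \cite{BP}.

Put $\rho(x,y)=d_X(xo,yo)$ and $K=e^\rho$. The orbit map is a quasi-isometry, so $\rho\ge\sigma d-O(1)$ for some $\sigma>0$. By stability of quasi-geodesics, $\rho$ is additive along word geodesics up to $O(1)$. This gives (D1).

Nica and \v Spakula \cite{NS} proved that any four points of a ${\rm CAT}(-1)$ space satisfy
\[
e^{(|xz|+|yz'|)/2}\le e^{(|xz'|+|yz|)/2}+e^{(|xy|+|zz'|)/2},
\]
where $|xy|$ is the distance. Rescale $X$, divide by the first term on the right and take logarithms; then exchange $z$ and $z'$. We find $\alpha>0$ such that, for all $x,y\in\Gamma$ and all adjacent $z,z'\in\Gamma$,
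\begin{equation}\label{holder}
|\rho(x,z)-\rho(y,z)-\rho(x,z')+\rho(y,z')|\lesssim e^{-\alpha(x|y)_z}.
\end{equation}
Here and below, Gromov products refer to $d$.

Let $\beta=\frac12\min\{\alpha,\sigma\}$, and take $p$ even with $\sum_ze^{-p\beta|z|}<\infty$. For $v\colon\Gamma\to\R$ put
\[
\|v\|_x^p=|v(x)|^p+\sum_{d(z,z')=1}e^{p\beta d(x,z)}\Bigl|\frac{v(z)}{K(x,z)}-\frac{v(z')}{K(x,z')}\Bigr|^p .
\]
Let $V$ be the space of functions for which this is finite at $x=1$. It is isometric to a closed subspace of $\ell^p$. Let $\pi$ be the action by translations, $e_y=K(y,\cdot)$ and $\theta_x(v)=v(x)$. Then $\|e_y\|_y=1$ and $\theta_x(e_y)=K(x,y)$.

Fix $x,y$ with $n=d(x,y)$, and $v$ with $\|v\|_y=1$. Write $v/K(x,\cdot)=fm$, where $f=v/K(y,\cdot)$ and $m=K(y,\cdot)/K(x,\cdot)$. For $z\in\Gamma$ put $i=(y|z)_x$ and $j=(x|y)_z$, so that $d(x,z)=i+j$ and $d(y,z)=n-i+j$. Using a centre of the triangle $xyz$, and then \eqref{holder}, we get for $z'$ adjacent to $z$
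\[
m(z)\lesssim K(x,y)e^{-2\sigma i},\qquad|m(z)-m(z')|\lesssim m(z)e^{-\alpha j}.
\]
On the other hand $|f(z)-f(z')|\le e^{-\beta d(y,z)}$. Summing along $[y,x]$ gives $|f(x)|\lesssim1$. The point of $[x,z]$ at distance $t$ from $x$ is at distance at least $n-i+|t-i|$ from $y$, so summing along $[x,z]$ gives $|f(z)|\lesssim|f(x)|+e^{-\beta(n-i)}$. By the choice of $\beta$,
\begin{multline*}
\frac{e^{\beta d(x,z)}}{K(x,y)}\,|(fm)(z)-(fm)(z')|\\
\lesssim e^{-\beta n}e^{\beta d(y,z)}|f(z)-f(z')|+\bigl(|f(x)|+e^{-\beta n}\bigr)e^{-\beta d(x,z)}.
\end{multline*}
Since $v(x)=K(x,y)f(x)$, taking $\ell^p$ norms yields
\[
\|v\|_x\lesssim K(x,y)\bigl(|f(x)|+e^{-\beta n}\bigr).
\]
This shows that $\pi$ acts on $V$ by bounded operators, and it proves both (D2) and (D3). The representation is faithful because $V$ contains the finitely supported functions. \qed

\section{From dominated representations to bounded area}\label{sec3}

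We now construct the geometry.

\begin{theo}\label{domain}
Let $(\pi,e_1,\theta)$ be a positively dominated representation, $\bA=\{\theta=1\}$ and $\hat e_x=e_x/K(1,x)$. There is a Gromov hyperbolic convex domain $\cC\subset\bA$, containing the points $\hat e_x$, on which $\pi$ induces a convex cocompact action, and
\begin{equation}\label{dist}
d_\cC(\hat e_x,\hat e_y)=\tfrac12\ln\bigl(K(x,y)K(y,x)\bigr)+O(1).
\end{equation}
\end{theo}

In finite dimension, invariant strictly convex domains are obtained from Anosov representations in \cite{DGK,Zim}. Here bounded sets are not compact, so strict convexity is not enough and we need uniform estimates at all scales. We get them from an explicit defining function.

\subsection{Proof of Theorem \ref{domain}}

The proof has seven steps. In Steps 1 and 2 we show that the orbit has a compact convex hull, and that the vectors close to this hull in all the norms $\|\cdot\|_x$ can be located in $\Gamma$ by a ``centre''. Step 3 defines $\cC$. Step 4 shows that, seen from the centre, the defining function is uniformly smooth and uniformly convex. Steps 5 and 6 deduce that all the limits of plane sections which we need are strictly convex, whence hyperbolicity. Step 7 deals with the action.

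By (D1), $K$ changes by a bounded factor when its arguments move by a bounded distance. Indeed, if $x,x'$ are adjacent, then $K(x,y)\lesssim\|e_y\|_x\lesssim\|e_y\|_{x'}\lesssim K(x',y)$ by (D2), and the second argument is treated in the same way. Applying (D3) to the vector $v-\theta_x(v)e_y/K(x,y)$, whose norm $\|\cdot\|_y$ is $\lesssim\|v\|_y$ by (D2), we get
\begin{equation}\label{dom}
\Bigl\|v-\frac{\theta_x(v)}{K(x,y)}e_y\Bigr\|_x\lesssim\eps(d(x,y))\,K(x,y)\|v\|_y\qquad(v\in V).
\end{equation}
In particular,
\begin{equation}\label{dom1}
\|v-\hat e_z\|\lesssim\eps(|z|)\,K(1,z)\|v\|_z\qquad(v\in\bA).
\end{equation}

\step{1}{The convex hull of the orbit}
If $z\in[1,x]$, then $\|\hat e_x\|_z\lesssim1/K(1,z)$ by (D1) and (D2). So $\|\hat e_x-\hat e_z\|\lesssim\eps(|z|)$ by \eqref{dom1}. Hence the points $\hat e_x$ form a totally bounded set, and their closed convex hull $Z\subset\bA$ is compact. The cone $\R_{>0}Z$ is the closed convex cone spanned by the $e_x$, with $0$ removed, so it is $\Gamma$-invariant.

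\step{2}{Centres}
Let $z$ be a vertex of $[x,y]$. For every $w\in\Gamma$, the point $z$ is within $\delta$ of $[x,w]$ or of $[y,w]$. So by (D1) there is a constant $c>0$ such that the form
\[
\Phi=\frac{\theta_x}{K(x,z)}+\frac{\theta_y}{K(y,z)}
\]
satisfies $\Phi(e_w)\ge4c\,\theta_z(e_w)$. We may assume $cK(1,1)\le1$. By linearity, $\Phi\ge4c\,\theta_z$ on $\R_{>0}Z$. By (D2), the norm of $\Phi$ relative to $\|\cdot\|_z$ is $O(1)$. We can therefore fix $\eta>0$, independent of $x,y,z$, such that $\Phi\ge2c\,\theta_z$ on the invariant cone
\[
\cK=\bigcap_{w\in\Gamma}\pi(w)\,\R_{>0}\{v\in\bA:\dist(v,Z)\le\eta\}.
\]
This cone contains $Z$, and $\|v\|_w\asymp\theta_w(v)$ for all $v\in\cK$ and $w\in\Gamma$.

Let $v\in\cK$. Every vertex $z$ of $[x,y]$ satisfies $\theta_x(v)\ge cK(x,z)\theta_z(v)$ or $\theta_y(v)\ge cK(y,z)\theta_z(v)$. The first inequality holds at $z=x$ and the second at $z=y$. So they hold, respectively, at two equal or adjacent vertices. Thus there is $z\in[x,y]$ with
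\[
\theta_x(v)\gtrsim K(x,z)\theta_z(v)\quad\text{and}\quad\theta_y(v)\gtrsim K(y,z)\theta_z(v).
\]
Suppose that $\inf_w\theta_w(v)>0$ and that $\theta_x(v)\le2\inf_w\theta_w(v)$. The first inequality then bounds $d(x,z)$. The second, together with (D2), gives
\begin{equation}\label{centre}
\theta_y(v)\asymp K(y,x)\,\theta_x(v)\qquad\text{for all }y\in\Gamma .
\end{equation}
In particular the infimum is attained. We call \emph{centre} of $v$ any $x$ where it is attained. Estimate \eqref{centre} holds at every centre, with constants independent of $v$.

\step{3}{Definition of the domain}
Let $q$ be the function given by Lemma \ref{smooth} for $Z$ and $\eta$, and let $\psi(t)=\max\{t-1,0\}^{p+2}$. Choose $m\ge1$ with $\sum_yK(y,1)^{-m}<\infty$. On the convex cone where all the $\theta_y$ are positive, put
\begin{gather*}
G_y(v)=\theta_y(v)\,\psi\Bigl(q\Bigl(\frac{\pi(y)^{-1}v}{\theta_y(v)}\Bigr)\Bigr),\qquad G=\sum_{y\in\Gamma}G_y,\\
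H=\Bigl(\sum_{y\in\Gamma}\theta_y^{-m}\Bigr)^{-1/m},\qquad F=G-H .
\end{gather*}
We allow $G=+\infty$ and $H=0$. Each $G_y$ is the homogeneous extension of a convex function on an affine hyperplane, so $G$ is convex. The function $H$ is a decreasing limit of concave functions. Thus $F$ is convex, homogeneous of degree one and $\Gamma$-invariant. We define
\[
\widehat\cC=\{F<0\},\qquad\cC=\widehat\cC\cap\bA .
\]
If $v\in\widehat\cC$, then $0\le G_y(v)<H(v)\le\theta_y(v)$ for all $y$. So the value of $q$ occurring in $G_y(v)$ is less than $2$. Hence $v\in\cK$, and $v$ has a centre. In particular $\cC$ is bounded.

\step{4}{The defining function seen from the centre}
We claim that there are $r_0>r_1>0$ and $t_0>0$ such that the following holds, with uniform constants, for every $u\in\cK\cap\bA$ with centre $1$. Balls are taken in $\bA$.
\begin{enumerate}[(i)]
\item On $B(u,r_0)$ we have $H\asymp1$, and $F$ is of class $C^{p+1}$ with derivatives of order at most $p+1$ of size $O(1)$.
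\item If $F(u)\ge-t_0$, then for $h\in\ker\theta$ with $\|h\|\le r_1$,
\[
F(u+h)+F(u-h)-2F(u)\gtrsim\|h\|^p .
\]
\end{enumerate}

The forms $\theta_y/K(y,1)$ have norm $O(1)$, and are $\asymp1$ at $u$ by \eqref{centre}. So they are $\asymp1$ on a ball $B(u,r_0)$. By the choice of $m$, we have $H\asymp1$ on this ball, and the derivatives of $H$ of each order are bounded there. For $v$ in this ball, \eqref{dom} gives
\[
\Bigl\|\frac{\pi(y)^{-1}v}{\theta_y(v)}-\hat e_{y^{-1}}\Bigr\|\lesssim\eps(|y|).
\]
Since $q\le1/2$ on $Z$ and $q$ is Lipschitz on bounded sets, $G_y$ vanishes on $B(u,r_0)$ as soon as $|y|$ exceeds a constant. The remaining terms are $C^{p+1}$ with bounded derivatives. This proves (i).

Choose $t_0$ so that $H(u)\ge2t_0$ always. If $F(u)\ge-t_0$, then $G(u)\ge t_0$, so $G_y(u)\gtrsim1$ for some $y$ with $|y|=O(1)$. The map $T_y(v)=\pi(y)^{-1}v/\theta_y(v)$ is uniformly bi-Lipschitz on $B(u,r_0)$, and $\psi'(q(T_yu))\gtrsim1$. Put $a=T_y(u+h)$, $b=T_y(u-h)$ and $\mu=\theta_y(u+h)/(2\theta_y(u))$. Then $T_yu=\mu a+(1-\mu)b$, and $\mu\in[\frac14,\frac34]$ if $r_1$ is small. By convexity of $\psi$ and Lemma \ref{smooth},
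\begin{multline*}
G_y(u+h)+G_y(u-h)-2G_y(u)\\
\ge2\theta_y(u)\,\psi'(q(T_yu))\bigl(\mu q(a)+(1-\mu)q(b)-q(T_yu)\bigr)\gtrsim\|h\|^p .
\end{multline*}
As $F-G_y$ is convex, (ii) follows.

Every point of $\widehat\cC$ can be translated and rescaled to such a point $u$. So (i) shows that $\cC$ is open.

Next, let $Z_0=\{w\in Z:\theta_y(w)\ge1\text{ for all }y\}$. This set is compact and its points have centre $1$, so $H>0$ on $Z_0$. As $G=0$ on $\R_{>0}Z$, we get $Z_0\subset\cC$. By (D1) each $\hat e_x$ has a centre, so it lies in $\Gamma Z_0\subset\cC$. Thus $\cC$ is a convex domain containing the points $\hat e_x$.

\step{5}{The domain is uniformly convex}
We show that for every $\alpha>0$ there is $\beta>0$ such that
\begin{equation}\label{uc}
a,b\in\cC,\ \ \|a-b\|\ge\alpha\quad\Longrightarrow\quad B\bigl(\tfrac{a+b}2,\beta\bigr)\subset\cC .
\end{equation}
Let $x$ be a centre of $v=(a+b)/2$. By \eqref{centre},
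\[
\|a\|_x\lesssim\theta_x(a)\le2\theta_x(v)\lesssim1/K(1,x),
\]
and the same holds for $b$. So $\|a-b\|\lesssim\eps(|x|)$ by \eqref{dom1}, and $|x|$ is bounded in terms of $\alpha$.

Therefore the projective transformation $x^{-1}$ is bi-Lipschitz on the closure of $\cC$, and $\theta_x\asymp_\alpha1$ there, with constants depending only on $\alpha$. The point $u=x^{-1}v$ has centre $1$ and divides $[x^{-1}a,x^{-1}b]$ in a ratio $\asymp_\alpha1$. So there is $h$ with $1\lesssim_\alpha\|h\|\le r_1$ and $u\pm h\in\cC$. Either $F(u)<-t_0$, or (ii) gives $-F(u)\gtrsim\|h\|^p$. In both cases (i) shows that $\cC$ contains a ball about $u$ of radius $\gtrsim_\alpha1$. Applying $x$ proves \eqref{uc}.

\step{6}{The domain is Gromov hyperbolic}
By Step 5 the geodesics of $\cC$ are its segments. Suppose that there are $a_n,b_n,c_n\in\cC$ and $u_n\in[a_n,b_n]$ with
\[
d_\cC(u_n,[a_n,c_n]\cup[b_n,c_n])\longrightarrow\infty .
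\]
We may assume that $u_n$ has centre $1$. By John's theorem we can identify the affine plane through $a_n,b_n,c_n$ with $\R^2$, in such a way that $u_n=0$ and that the norm of $V$ is within a factor $\sqrt2$ of the Euclidean norm. Let $D_n\subset\R^2$ be the section of $\cC$ by this plane. After extraction there are two cases.

If $F(u_n)$ stays away from $0$, then by (i) the $D_n$ contain a fixed disc about $0$. They are uniformly bounded, so a subsequence converges to a convex domain containing $0$. This domain is strictly convex by \eqref{uc}.

If $F(u_n)\to0$, then (i) and (ii) allow us to apply Lemma \ref{blow}. Up to projective maps fixing $0$, a subsequence of $D_n$ again converges to a strictly convex domain containing $0$.

In both cases we may assume that the vertices converge, and this contradicts Lemma \ref{limit}.

\step{7}{The action}
Since $\theta_x>0$ on $\widehat\cC$, we have $M(e_y/e_x)\ge K(x,y)/K(x,x)$. The cone $\widehat\cC$ contains a $\|\cdot\|_x$-ball of fixed radius about $e_x$, so $M(e_y/e_x)\lesssim\|e_y\|_x\lesssim K(x,y)$. Now \eqref{birk} gives \eqref{dist}. By (D1), only finitely many elements of $\Gamma$ move a given point by at most a given distance.

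The set $Y=Z\cap\cC$ is convex, invariant and closed in $\cC$. Each of its points has a centre, so $Y=\Gamma Z_0$. The action is therefore convex cocompact. \qed

\subsection{Proofs of Theorems \ref{main} and \ref{metric} and of Corollary \ref{anosov}}

A finite group acts faithfully and orthogonally on the unit ball of $\ell^2$, so we only consider infinite groups. Theorems \ref{rephilb} and \ref{domain} give a faithful convex cocompact action on a Gromov hyperbolic domain in an affine hyperplane of $\ell^2$. Its ideal triangles have bounded area by \cite{CVV}. With Proposition \ref{easy}, this proves Theorem \ref{main}. Theorems \ref{replp} and \ref{domain} prove Theorem \ref{metric}\,(b).

For Theorem \ref{metric}\,(a), let $D$ be such that every point of $X$ is within $D$ of $\Gamma o$. For $R>2D$, the elements $g$ with $d_X(o,go)\le R$ generate $\Gamma$. Subdividing a geodesic of $X$ shows that the associated word length satisfies
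\[
d_X(o,go)\le R\,|g|\le\frac R{R-2D}\,d_X(o,go)+R .
\]
It suffices to apply Theorems \ref{rephilb} and \ref{domain} to this word metric, with $R$ large and a smaller $\eps$.

Finally, let $\pi$ be given by Theorem \ref{rephilb}. By (D2) and (D3),
\[
s_1(\pi(g))\asymp K(1,g),\qquad s_2(\pi(g))\le\eps(|g|)K(1,g).
\]
The product $s_1(T)s_2(T)=\|\Lambda^2T\|$ is submultiplicative. Cut a geodesic word for $g$ into pieces of length $n$ and a remainder. By (D1) there is a constant $C$, independent of $n$, such that
\[
s_2(\pi(g))\lesssim_n(C\eps(n))^{\lfloor|g|/n\rfloor}s_1(\pi(g)).
\]
Corollary \ref{anosov} follows by fixing $n$ with $C\eps(n)<1$. \qed

\appendix
\section{Technical lemmas}

The first two lemmas use the notation of Section \ref{sec2}. The first is a form of the usual local-to-global principle for broken geodesics.

\begin{lema}\label{chain}
Let $(x_0,\dots,x_k)$ be a chain, $t_i=(x_{i-1}|x_{i+1})_{x_i}$ for $0<i<k$, and $w\in\Gamma$.
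\begin{enumerate}[\rm(a)]
\item If $0<i<k$ and $(x_{i-1},x_i)$ moves away from $w$, then
\[
(w|x_{i+1})_{x_i}\le t_i+\delta\quad\text{and}\quad d(w,x_{i+1})\ge d(w,x_i)+L'.
\]
So once a step moves away from $w$, all later steps do.
\item We have $d(x_i,x_j)\ge L'|i-j|$, and each interior vertex $x_i$ is within $t_i+3\delta$ of $[x_0,x_k]$.
\item If $x_0$ and $x_k$ are within $r$ of a geodesic $\gamma$, then all vertices are within $r+2A$ of $\gamma$. A straight vertex at distance more than $r+5\delta$ from $x_0$ and $x_k$ is within $5\delta$ of $\gamma$.
\end{enumerate}
\end{lema}

\begin{proof}
(a) The assumption gives $(w|x_{i-1})_{x_i}\ge L/2>t_i+\delta$. The first inequality follows from \eqref{four}, and it implies the second because $2A+2\delta\le3A$.

(b) The first assertion follows from (a) with $w=x_i$. With $w=x_0$ we get $(x_0|x_{i+1})_{x_i}\le t_i+\delta$. Applied to the reversed chain, (a) shows that $(x_{i+1},x_i)$ moves away from $x_k$, so $(x_k|x_{i+1})_{x_i}\ge L/2$. By \eqref{four}, $(x_0|x_k)_{x_i}\le t_i+2\delta$.

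(c) This follows from (b), since geodesic quadrilaterals are $2\delta$-slim.
\end{proof}

\begin{lema}\label{glue}
Let $z,z'\in\Gamma$ be within $5\delta$ of $[x,y]$, with $d(x,z')\ge d(x,z)+L$. Let $(z_0,\dots,z_k)$ be a subdivision of $[z,z']$ into steps. If the step $(a,z)$ moves away from $x$, then $(a|z_1)_z\le A$. If the step $(b,z')$ moves away from $y$, then $(z_{k-1}|b)_{z'}\le A$.
\end{lema}

\begin{proof}
Points of $[x,y]$ nearest to $z$ and to $z'$ occur in this order, since $L>10\delta$. Hence $(x|z_1)_z\le(x|z')_z\le10\delta$. As $(x|a)_z\ge L/2$, inequality \eqref{four} gives $(a|z_1)_z\le11\delta$. In the same way $(y|z_{k-1})_{z'}\le10\delta$, which gives the second assertion.
\end{proof}

\begin{lema}\label{smooth}
Let $p$ be even, $Z\subset\ell^p$ compact and convex, and $\eta>0$. There is a smooth function $q\colon\ell^p\to[0,\infty)$, bounded on bounded sets together with each of its derivatives, such that $q\le1/2$ on $Z$, such that $q(v)\le2$ implies $\dist(v,Z)\le\eta$, and such that for $0\le\mu\le1$
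\[
\mu q(a)+(1-\mu)q(b)-q(\mu a+(1-\mu)b)\gtrsim\min\{\mu,1-\mu\}\,\|a-b\|^p .
\]
\end{lema}

\begin{proof}
Let $\Pi$ be the projection onto finitely many coordinates, chosen so that $(6/\eta)^p\|w-\Pi w\|^p\le1/8$ on $Z$. By mollifying $(9/\eta)\dist(\cdot,\Pi Z)$ on the range of $\Pi$, we obtain a smooth convex function $\phi\ge0$ which differs from it by at most $1/8$. Put
\[
q(v)=(6/\eta)^p\|v-\Pi v\|^p+\phi(\Pi v)+c_0\|\Pi v\|^p,
\]
with $c_0>0$ so small that $q\le1/2$ on $Z$. The regularity holds because $\|\cdot\|^p$ is a continuous polynomial. If $q(v)\le2$, then $\|v-\Pi v\|\le\eta/3$ and $\|\Pi v-\Pi w\|\le\eta/3$ for some $w\in Z$, so $\|v-w\|\le\eta$.

For $\mu=1/2$, the last inequality follows from $(s+t)^p+(s-t)^p-2s^p\ge2t^p$. The general case follows because its left side is a concave function of $\mu$ vanishing at $0$ and $1$.
\end{proof}

\begin{lema}\label{blow}
Let $F_n$ be convex functions of class $C^{p+1}$ on a disc $B\subset\R^2$ centred at $0$, with uniformly bounded derivatives of order $p+1$. Suppose that $t_n=-F_n(0)$ is positive and tends to $0$, and that for some $c>0$
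\[
F_n(h)+F_n(-h)-2F_n(0)\ge c\,|h|^p\qquad(h\in B).
\]
Let $D_n$ be convex domains with $D_n\cap B=\{F_n<0\}$. Then, along a subsequence, there are projective maps fixing $0$ which send the $D_n$ to convex domains converging to a strictly convex domain containing $0$.
\end{lema}

\begin{proof}
Write $F_n=-t_n+l_n+R_n$, where $l_n=dF_n(0)$ and $R_n\ge0$. For large $n$ the set
\[
E_n=\{h\in B:|l_n(h)|\le t_n,\ R_n(h)+R_n(-h)\le t_n\}
\]
is a symmetric convex body of diameter $O(t_n^{1/p})$. By John's theorem there is a linear map $A_n$ such that $A_n^{-1}E_n$ lies between the discs of radii $1$ and $\sqrt2$. Put $f_n=t_n^{-1}F_n\circ A_n$. Then $|f_n|\le2$ on the unit disc, and the derivatives of order $p+1$ of $f_n$ are $O(\|A_n\|^{p+1}/t_n)=O(t_n^{1/p})$. By Taylor's formula, a subsequence converges in $C^1$ on compact sets to a convex polynomial $f=-1+l+R$, where $l=df(0)$.

If $|h|=2$, then $A_nh\notin E_n$. In the limit, $|l(h)|\ge1$ or $R(h)+R(-h)\ge1$. So $f$ is constant on no line through $0$. This has three consequences for the open convex set $D=\{f<0\}$.
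\begin{itemize}
\item The closure of $D$ contains no line. Otherwise $f$ would be bounded above, hence constant, on the parallel line through $0$.
\item The boundary of $D$ contains no segment. Otherwise the polynomial $f$ would vanish on a whole line.
\item The set $D$ has at most one direction of recession. Otherwise these directions would fill a cone with non-empty interior. A convex polynomial on $\R$ which is bounded above on a half-line is affine. So the homogeneous parts of $f$ of degree at least $2$ would vanish on this cone, and $f$ would be affine, hence constant on a line through $0$.
\end{itemize}

The convex function $f$ has at most one zero on each ray from $0$, and changes sign there. So the gauges of the sets $A_n^{-1}D_n$ converge pointwise to that of $D$. Equivalently, their polars converge to the polar $D^\circ$, which is compact with non-empty interior. Let $\nu$ be an interior point of $D^\circ$. The projective map $h\mapsto h/(1-\nu(h))$ translates the polars by $-\nu$. For large $n$ it therefore sends the $A_n^{-1}D_n$ to convex domains converging to the image of $D$. The boundary of this image consists of the image of $\partial D$ and at most one other point, so it contains no segment.
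\end{proof}

\begin{thebibliography}{DFWZ23}

\bibitem[Ben03]{Ben03} Y.~Benoist, \emph{Convexes hyperboliques et fonctions quasisym\'etriques}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{97} (2003), 181--237.

\bibitem[Ben04]{Ben04} Y.~Benoist, \emph{Convexes divisibles I}, Algebraic groups and arithmetic, Tata Inst. Fund. Res., 2004, 339--374.

\bibitem[BH99]{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BIM05]{BIM} M.~Burger, A.~Iozzi and N.~Monod, \emph{Equivariant embeddings of trees into hyperbolic spaces}, Int. Math. Res. Not. (2005), no.~22, 1331--1369.

\bibitem[BP03]{BP} M.~Bourdon and H.~Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. \textbf{558} (2003), 85--108.

\bibitem[BPS19]{BPS} J.~Bochi, R.~Potrie and A.~Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. \textbf{21} (2019), 3343--3414.

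\bibitem[BS00]{BS} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. \textbf{10} (2000), 266--306.

\bibitem[Can25]{Can} R.~D. Canary, \emph{Kleinian viewpoints on higher rank worlds}, arXiv:2510.21334.

\bibitem[CVV06]{CVV} B.~Colbois, C.~Vernicos and P.~Verovic, \emph{Area of ideal triangles and Gromov hyperbolicity in Hilbert geometry}, arXiv:math/0604389.

\bibitem[DFWZ23]{DFWZ} S.~Douba, B.~Fl\'echelles, T.~Weisman and F.~Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

\bibitem[DGK17]{DGK} J.~Danciger, F.~Gu\'eritaud and F.~Kassel, \emph{Convex cocompact actions in real projective geometry}, arXiv:1704.08711.

\bibitem[dlH93]{dlH} P.~de~la Harpe, \emph{On Hilbert's metric for simplices}, Geometric group theory, Vol.~1, Cambridge Univ. Press, 1993, 97--119.

\bibitem[DS26]{DS} B.~Duchesne and C.-L. Simon, \emph{The variety of group actions on all algebraic real hyperbolic spaces}, arXiv:2603.03863.

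\bibitem[FH74]{FH} J.~Faraut and K.~Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier \textbf{24} (1974), 171--217.

\bibitem[GV85]{GV} I.~Gessel and G.~Viennot, \emph{Binomial determinants, paths, and hook length formulae}, Adv. Math. \textbf{58} (1985), 300--321.

\bibitem[Kap05]{Kap} M.~Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. \textbf{9} (2005), 1915--1951.

\bibitem[KN02]{KN} A.~Karlsson and G.~A. Noskov, \emph{The Hilbert metric and Gromov hyperbolicity}, Enseign. Math. \textbf{48} (2002), 73--89.

\bibitem[Lin73]{Lin} B.~Lindstr\"om, \emph{On the vector representations of induced matroids}, Bull. London Math. Soc. \textbf{5} (1973), 85--90.

\bibitem[LN14]{LN} B.~Lemmens and R.~Nussbaum, \emph{Birkhoff's version of Hilbert's metric and its applications in analysis}, Handbook of Hilbert geometry, Eur. Math. Soc., 2014.

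\bibitem[MP14]{MP} N.~Monod and P.~Py, \emph{An exotic deformation of the hyperbolic space}, Amer. J. Math. \textbf{136} (2014), 1249--1299.

\bibitem[N\v S16]{NS} B.~Nica and J.~\v Spakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. \textbf{10} (2016), 951--964.

\bibitem[OAI26]{OAI} OpenAI, \emph{A hyperbolic group with no geometric CAT(0) action}, preprint, September 2026, github.com/openai/math.

\bibitem[PS86]{PS} T.~Pytlik and R.~Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. \textbf{157} (1986), 287--309.

\bibitem[Xu24]{Xu} D.~Xu, \emph{Convex-cocompact representations into the isometry group of the infinite-dimensional hyperbolic space}, arXiv:2402.12294.

\bibitem[Zim17]{Zim} A.~Zimmer, \emph{Projective Anosov representations, convex cocompact actions, and rigidity}, arXiv:1704.08582.

\end{thebibliography}
\end{document}
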